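\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{com}{Comment}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\begin{document}
\title{Rigidity of quadratic polynomials and local connectivity of the Mandelbrot set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Mandelbrot set is locally connected. The main case is that of an infinitely renormalizable map $z^2+c$ whose renormalizations are all satellite, with rotation numbers of unbounded denominators. It is settled by two estimates on multipliers that do not depend on the period: an extension theorem for the inverse multiplier map, and a bound of Yoccoz type. The length--area argument behind the second estimate also handles maps with infinitely many primitive renormalizations. The remaining parameters are covered by theorems of Yoccoz and of Dudko and Lyubich.
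\end{abstract}

\section{Introduction}\label{s1}

\begin{theo}\label{mlc}
The Mandelbrot set $M$ is locally connected.
\end{theo}

This is the MLC conjecture of Douady and Hubbard~\cite{DH1}. It is known to be equivalent to the combinatorial rigidity of quadratic polynomials, and to imply the density of hyperbolic maps among them. The work of Yoccoz (see~\cite{H} and~\cite[Sect.~2]{D}) reduces it to the following statement:
\begin{equation}\label{nest}
\mbox{\it every strictly decreasing sequence of copies of $M$ shrinks to a point.}
\end{equation}

For primitive copies, (\ref{nest}) was proved under various restrictions on the combinatorics by Lyubich~\cite{Ly}, Kahn~\cite{K}, Kahn and Lyubich~\cite{KL2}, and Kahn, Kapiamba and Lyubich~\cite{KKL}. Dudko and Lyubich~\cite{DL} proved it whenever the relative periods are bounded. All these proofs go through complex bounds.

For a cascade of satellite copies, complex bounds fail in general, and the Julia set need not be locally connected. Let $t_m=p_m/q_m$ be the rotation numbers of the cascade and $n_m$ its periods. Levin~\cite{L2} proved (\ref{nest}) if $\limsup n_m^{-1}\log q_m>0$, and also if $q_m\to\infty$ and $\limsup|t_{m+1}|^{1/q_m}<1$. Cheraghi and Shishikura~\cite{CS} proved it for rotation numbers of high type that satisfy a growth condition. The survey~\cite{D} singles out the general unbounded satellite case as one of the two remaining problems. We remove all growth conditions.

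\begin{theo}\label{sat}
Let $t_m=p_m/q_m\in(-1/2,1/2]\setminus\{0\}$ be any rational numbers with $\limsup q_m=\infty$. Let $W^0,W^1,\dots$ be hyperbolic components such that $W^{m+1}$ is attached to $W^m$ at the internal argument $t_m$. Then the copies of $M$ associated with the $W^m$ shrink to a point.
\end{theo}

The strategy is that of~\cite{L1,L2}. One continues the inverse of the multiplier map beyond the unit disk, and shows that the next copy lies in the image of the continuation. In~\cite{L2} the domain of continuation shrinks exponentially with the period $n$, while the Pommerenke--Levin--Yoccoz inequality~\cite{H} bounds the logarithm of the modulus of the multiplier only by $2n\log 2/q$. Here both estimates are made independent of $n$.

The main new tool is Lemma~\ref{protect}. The iterate $f^n$ has at most $n$ critical values, so their complement has hyperbolic area $O(n)$. Hence one of $n$ disjoint annuli has bounded area. If its modulus is $1/\ell$, it contains a closed curve of length $O(\sqrt\ell)$ rather than $O(\ell)$. The gap between $\sqrt\ell$ and $\ell$ drives all our a priori bounds.

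\begin{com}\rm
Lemma~\ref{protect} plays the role of the Covering Lemma of Kahn and Lyubich~\cite{KL1}. The analysis of degeneration by wide rectangles, and the idea of reducing it to an invariant arc, are due to Kahn~\cite{K}. The difficulty caused by preimages that spread along a rectangle was identified in~\cite{DL}. Lemma~\ref{crit} starts from Levin's formula for the derivative of the multiplier~\cite{L1} and from Thurston's contraction principle. Lemma~\ref{step} is a period-free form of the bifurcation lemma of~\cite[Sect.~4.2]{L2}.
\end{com}

Sect.~\ref{mult} states three results, Theorems~\ref{ext}--\ref{prim}, and Sect.~\ref{rig} derives Theorems~\ref{mlc} and~\ref{sat} from them. Sect.~\ref{cyc} contains the basic estimates. Theorems~\ref{yoc}, \ref{ext} and~\ref{prim} are proved in Sects.~\ref{nprim}, \ref{bif} and~\ref{primsec} respectively. Some classical tools, (A1)--(A5), are stated in the Appendix.

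We write $f=f_c$ for $z^2+c$, and $c_t=f^t(0)$. The disk of center $a$ and radius $r$ is $B(a,r)$. The letter $C$ denotes large constants, which may change from line to line and never depend on a period. The modulus of $\{1<|z|<R\}$ is $(\log R)/2\pi$.

\section{Multipliers}\label{mult}
\subsection{Hyperbolic components}\label{hyper}
For the facts in this subsection see~\cite{DH1,DH2,Mc,Mi}. Let $W$ be a hyperbolic component of period $n$. The multiplier $\rho_W$ maps $W$ conformally onto the unit disk and continues analytically to the wake of $W$. Its inverse is denoted by $\psi_W$. For $t=p/q\ne0$, let $W(t)$ be the component of period $nq$ attached at the point where $\rho_W=e^{2\pi it}$. A component that is not of this form is {\it primitive}.

The copy of $M$ associated with $W$ is denoted by $M_W$. Straightening is a homeomorphism $M_W\to M$ that takes copies to copies, and $\partial M_W\subset\partial M$. The primitive copies of period $n\ge2$ consist exactly of those $c$ for which $f^n$ is renormalizable with disjoint small Julia sets.

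Suppose that $0,c_1,\dots,c_{n-1}$ are distinct, and let $e$ be a path from $c_n$ to $0$ that avoids $c_1,\dots,c_{n-1}$. Compose $f$ with a homeomorphism that drags $c_n$ along $e$ and fixes these $n-1$ points. We get a branched covering whose critical point has period $n$. Call its Thurston class the {\it class} of $(f,e)$. The class does not change under continuous deformations of $(f,e)$.

We say that the class is $W$ if it contains the center of $W$. By Thurston's rigidity theorem~\cite{DH3}, this determines $W$. Deforming to the center shows that the class is $W$ in two cases:
\begin{itemize}
\item $c\in W$ and $e$ lies in the Fatou set;
\item $W$ is primitive, $c\in M_W$, and $e$ is close to the small filled Julia set.
\end{itemize}

\subsection{Analytic extension of the multiplier}
\begin{theo}\label{ext}
There is $\epsilon_0>0$ as follows. Let $W$ be obtained from the main cardioid by finitely many steps $W\mapsto W(t)$. Then $\psi_W$ extends to a holomorphic function in $B(0,e^{\epsilon_0})$, bounded by $5$.
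\end{theo}

\subsection{Copies}
\begin{theo}\label{yoc}
For every $\epsilon>0$ there is $Q$ such that, for every component $W$ of period $n\ge2$ and every $p/q$ with $q>Q$,
$$\log|\rho_W|<\epsilon\quad\mbox{on }M_{W(p/q)}.$$
\end{theo}

\begin{theo}\label{prim}
For primitive $W$, $\diam M_W\to0$ as the period of $W$ tends to infinity.
\end{theo}

\section{Rigidity}\label{rig}
\subsection{Proof of Theorem~\ref{sat}}
After straightening we may assume that $W^0$ is the main cardioid. Write $\rho_m,\psi_m$ for $\rho_{W^m},\psi_{W^m}$. By Theorem~\ref{yoc}, for infinitely many $m$ we have $\log|\rho_m|<\epsilon_0/2$ on the connected set $M_{W^{m+1}}$. The identity $\psi_m(\rho_m(c))=c$ holds near the root of this set, hence on all of it. Thus
$$M_{W^{m+1}}\subset\psi_m\big(B(0,e^{\epsilon_0/2})\big).$$
By Theorem~\ref{ext} the $\psi_m$ form a normal family in $B(0,e^{\epsilon_0})$. They map the unit disk onto the pairwise disjoint domains $W^m$, so all their limits are constant. Therefore the diameters of the sets above tend to zero. \qed

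\subsection{Proof of Theorem~\ref{mlc}}
We verify (\ref{nest}). Take a point of the intersection, and list all the copies $M_{W^0}\supset M_{W^1}\supset\cdots$ that contain it. If infinitely many $W^m$ are primitive, apply Theorem~\ref{prim}.

Otherwise $W^{m+1}=W^m(p_m/q_m)$ for all large $m$. If the $q_m$ are unbounded, apply Theorem~\ref{sat}. If they are bounded, apply~\cite[Theorem B]{DL}, by which a nest of copies with bounded relative periods shrinks to a point. \qed

\section{Cycles of continua}\label{cyc}
\subsection{Definitions}
Let $g$ be a quadratic polynomial or, for use in Sect.~\ref{primsec}, a quasiregular map of $\C$ of degree two with critical point $0$. In the second case we assume that all the iterates considered are $2$-quasiregular.

A {\it cycle of continua} of period $n\ge2$ is a family of disjoint, full, non-degenerate continua $E_i$, $i\in\Z/n\Z$, with $g(E_i)=E_{i+1}$ and $0\in E_0$. Put $\Omega=\C\setminus\bigcup E_i$. Let $\gamma_i$ be the closed hyperbolic geodesic of $\Omega$ around $E_i$, let $\ell_i$ be its length, and put $\ell=\max\ell_i$. The annuli $H_i$ between $E_i$ and $\gamma_i$ are disjoint, and $\md H_i=\pi/2\ell_i$. Pulling back $\gamma_j$ along the cycle for fewer than $n$ steps has degree at most two. Hence $\ell_i\ge\ell/4$ for all $i$.

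Let $S=\{0<\im z<\pi\}$. Let $\Pi_i:S\to\Omega$ be a universal covering such that $\R$ corresponds to the ideal boundary at $E_i$ and the middle line covers $\gamma_i$. Then $z\mapsto z+\ell_i$ is a deck transformation, and the lower half of $S$ covers $H_i$.

We denote by $G_E$ Green's function of $\hat\C\setminus E$ with pole at $\infty$, extended by zero to $E$. For an open set $U\supset E$, $\cp(E,U)$ is the infimum of the Dirichlet integrals of functions that equal $0$ near $E$ and $1$ outside $U$.

\subsection{Growth of the iterates}
\begin{lem}\label{protect}
Let $k\ge1$ and $0\le t\le kn$. For every $i$ there is a bounded open set $U\supset E_i$ such that
$$\cp(E_i,U)\le C_k\sqrt{\ell+1},\qquad G_{E_{i+t}}\circ g^t\le\exp(C_k\sqrt{\ell+1})\ \mbox{ on }U.$$
\end{lem}
\begin{proof}
Put $E=E_{i+t}$. If $\ell\le1$, it suffices to pull back $(E\cup H_{i+t})\cap\{G_E<1\}$ along the cycle. Let $\ell>1$, and suppose first that $g$ is a polynomial.

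The plane punctured at $g(0),\dots,g^{(k+1)n}(0)$ has hyperbolic area at most $2\pi(k+1)n$. So some $H_j$ has area at most $2\pi(k+1)$ in this metric. Choose $0\le s<n$ with $g^s(E)=E_j$, and points $p_1,p_2\in E$ that realize $\diam E$. Puncture the plane also at $g^s(p_1)$ and $g^s(p_2)$, and call the result $X$. This increases the metric pointwise and adds at most $4\pi$ to the total area. Hence $H_j$ has bounded area in $X$. By the definition of the modulus, $H_j$ contains a Jordan curve $\Gamma$ around $E_j$ of $X$-length at most $C\sqrt\ell$.

Pull $\Gamma$ back to curves $\Gamma'$ around $E$ and $\Gamma''$ around $E_i$. The degrees are at most $2^{k+1}$, and the maps $g^{-t-s}(X)\to g^{-s}(X)\to X$ are local isometries. Let $U$ be the union of the inside of $\Gamma''$ and the $1$-neighborhood of $\Gamma''$ in $g^{-t-s}(X)$. This neighborhood has area at most $C\sqrt\ell$. Using the distance to $\Gamma''$ as a test function, we get $\cp(E_i,U)\le C\sqrt\ell$.

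At some point of $\Gamma'$ we have $G_E\le C$. Otherwise $\{0<G_E<C\}$ would be an annulus of large modulus in $\Omega$, contrary to $\ell_{i+t}\ge1/4$. Next, $g^{-s}(X)\subset\C\setminus\{p_1,p_2\}$, and $\log\max(1,G_E)$ is Lipschitz in the hyperbolic metric of the latter domain. So $G_E\le\exp(C\sqrt\ell)$ on the $1$-neighborhood of $\Gamma'$. By the maximum principle the same holds inside $\Gamma'$, and hence on $g^t(U)$.

If $g$ is quasiregular, use at each time the conformal structure pulled back from the plane of $X$. Returning to the standard structure multiplies capacities by at most $2$ and is a quasi-isometry of the hyperbolic metrics.
\end{proof}

\begin{lem}\label{growth}
Let $E$ be a full continuum, or the union of two full continua that bound an annulus of modulus at most $1$. Let $u\ge0$ be continuous and subharmonic in $\C$, with $u=0$ on $E$. Suppose that $U\supset E$ is open and bounded, $\cp(E,U)\le L$, and $u\le e^L$ on $U$, where $L\ge1$. Then $\min(1,u)\le e^{CL}G_E$ in $\C$.
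\end{lem}
\begin{proof}
Let $Y$ be the component of $\hat\C\setminus U$ that contains $\infty$. By the maximum principle, $u\le e^L$ off $Y$. The hyperbolic surface $\hat\C\setminus E$ is a disk or an annulus, and its injectivity radius is bounded below. Compactly supported functions on it satisfy $\int\chi^2\le4\int|\nabla\chi|^2$. If $\chi=1$ on $Y$, every small ball of fixed radius that is centered on $Y$ and crossed by $Y$ contributes at least $1/C$ to $\int(\chi^2+|\nabla\chi|^2)$. Therefore $Y$ has hyperbolic diameter at most $CL$.

Since $G_E(z)\ge e^{-{\rm dist}(z,\infty)}$, the set $\{G_E\le e^{-CL}\}$ misses $Y$ for a suitable $C$. Compare $u$ with $e^{(C+1)L}G_E$ on this set by the maximum principle. Outside it the assertion is trivial.
\end{proof}

For a polynomial $f$, these lemmas give
\begin{equation}\label{gr}
\min(1,G_{E_{i+t}}\circ f^t)\le e^\lambda G_{E_i},\quad 0\le t\le n,\qquad\mbox{where }\lambda=C\sqrt{\ell+1}.
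\end{equation}
For $t=n$ the same holds with $E_i\cup E_j$ in place of $E_i$, provided these two sets bound an annulus of modulus at most $1$.

\subsection{Rectangles}\label{rect}
For an interval $J\subset\R$ put $R(J)=\{z\in S:\re z\in J\}$. We use the thick--thin decomposition of $\Omega$ in the following form (see~\cite{K,KL3}).

\smallskip
{\it The circles $\R/\ell_i\Z$ carry at most $6n$ disjoint arcs $J$ that cover all but a length $Cn$. For an arc $J$ on the $i$-th circle, $\Pi_i$ is injective on $R(J)$, and the upper side of $R(J)$ lies on a boundary line of $S$ over some $E_j$. The arcs come in pairs: the partner of $J$ lies on the $j$-th circle, its rectangle ends on $E_i$, and its length is $|J|+O(1)$.}
\smallskip

Indeed, the convex core of $\Omega$ has area less than $2\pi n$. So all but a length $Cn$ of $\bigcup\gamma_i$ is within a small fixed distance of another lift of one of these geodesics. The corresponding common perpendiculars are disjoint and pairwise non-homotopic, so there are at most $3n$ of them. Each gives a pair of arcs, from whose ends one removes pieces of bounded length.

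\begin{lem}\label{pair}
If $g=f$ is a polynomial and $\ell\ge C$, then some two of the $E_i$ bound an annulus in $\hat\C$ of modulus at most $C/\ell$.
\end{lem}
\begin{proof}
Some arc $J$ has length at least $\ell/C$. If $R(J)$ joins two different continua, we are done. Suppose that it joins $E_i$ to itself. Then it separates some $E_j$ from $\infty$ in $\hat\C\setminus E_i$, so $G_{E_i}\le Ce^{-\ell/C}$ on $E_j$. By (\ref{gr}), $G_{E_{i+t}}\le Ce^{\lambda-\ell/C}$ on $E_{j+t}$ for all $t$.

Choose $t$ so that $E'=E_{j+t}$ has the largest logarithmic capacity in the cycle, and put $E=E_{i+t}$. Let $\omega,\omega'$ be the equilibrium measures. Consider the numbers $\int G_E\,d\omega'$ and $\int G_{E'}\,d\omega$. Their difference is the logarithm of the ratio of the capacities, so it is non-negative. Their sum is the energy of $\omega-\omega'$, which by (A3) is at least $2\pi\md H_{i+t}\ge1/\ell$. Hence $\max_{E'}G_E\ge1/2\ell$. For large $\ell$ this is a contradiction.
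\end{proof}

\section{Non-primitive components}\label{nprim}
We prove Theorem~\ref{yoc}. Let $\epsilon\le1/2$, and suppose that $\log|\rho_W|\ge\epsilon$ somewhere on $M_{W(p/q)}$. This set is connected, and $|\rho_W|=1$ at its root. So it contains a parameter with an infinite critical orbit and with
$$\epsilon/2\le x\le\epsilon,\qquad x=\log|\rho|,\quad\rho=\rho_W(c).$$
We have to bound $q$, and may assume $q>5$. In this section constants may depend on $\epsilon$.

Put $F=f^n$ and $N=nq$. Call the small filled Julia sets $K_j$, $j\in\Z/N\Z$, {\it petals}. The $q$ petals with $j\equiv i\pmod n$ meet only at one point $\beta_i$ of the cycle with multiplier $\rho$, and this point disconnects none of them. Their unions $E_i$ form a cycle of continua of period $n$. We use the notation of Sect.~\ref{cyc}.

There are exactly $q$ accesses to $\beta_i$ from $\C\setminus E_i$, represented by external rays, and $F$ permutes them cyclically. Call their prime ends {\it corners}. They cut the ideal boundary at $E_i$ into $q$ arcs, one for each petal.

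In steps A--C we fix any $E=E_i$. We normalize the plane so that $\beta_i=0$ and $\diam E=1$.

\medskip
{\it A. Paths to the corners.}
Since $G_E(z)\le C|z|^{1/2}$, (\ref{gr}) shows that $F$ is bounded by $C$ on $B(0,e^{-C\lambda})$. Let $\Phi$ be the entire function with $\Phi(\rho w)=F(\Phi(w))$, $\Phi(0)=0$, $\Phi'(0)=1$. As $x\ge\epsilon/2$, it is univalent on $B(0,e^{-C\lambda})$, with a larger $C$.

{\bf Claim.} {\it We have $q\le C\lambda$. For every large $A$ and every corner, there is a path in $B(0,2e^{-A\lambda})\setminus E$ that tends to this corner and contains a point where $G_E\ge\exp(-C_A\lambda^2)$.}

Put $u=\min(1,G_E\circ\Phi)$. By (\ref{gr}), $u(w/\rho)\ge e^{-\lambda}u(w)$. By the Schwarz lemma, $u(w_0)=1$ for some $|w_0|\le C$. Let $r=e^{-A\lambda}$ and $m=\lceil A'\lambda\rceil$, with $A'$ large in terms of $A$. The points $w_k=w_0\rho^{-k}$, $m\le k\le2m$, satisfy
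$$|w_k|\le re^{-m\epsilon/4},\qquad u(w_k)\ge e^{-2m\lambda}.$$
Suppose that they lie in different components of $\{u>e^{-3m\lambda}\}\cap B(0,r)$. The angular widths of these components add up to at most $2\pi$. So (A1) gives, for one $k$,
$$u(w_k)\le e^{-3m\lambda}+Ce^{-m^2\epsilon/10},$$
which is false for large $A'$.

Hence some $w_k$ and $w_{k'}$, $k<k'$, are joined in $B(0,r)$ by a path on which $u>0$. Its images under the powers of $\rho^{k-k'}$ form a curve that tends to $0$, and $u>0$ on this curve too. The image of the curve under $\Phi$ tends to a corner, which is fixed by $F^{k'-k}$. Thus $q\le m\le C\lambda$. Dividing the curve by $\rho^j$, $0\le j<q$, gives paths to all the corners. The Claim is proved.

If $\ell$ is bounded, the Claim bounds $q$. So from now on $\ell$ is large and $\lambda^2\asymp\ell$.

\medskip
{\it B. Disks around the cycle.}
Since $q\le C\lambda$, we can choose $r'=e^{-C\lambda}$ so that $\Phi$ is univalent on $B(0,100r'|\rho|^{3q})$. Let $\Delta_i\subset\Delta_i''\subset\Delta_i'$ be the images under $\Phi$ of the disks of radii $r'/4$, $r'/2$, $r'$.

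For $t\le2N$ the map $f^t\circ\Phi$ is univalent on $B(0,100r')$. On $B(0,50r')$ it omits all points of the cycle other than $\beta_{i+t}$, since such a value would be taken both at $w$ and at $\rho w$. By Koebe's theorem, $f^t(\Delta_i')$ lies in the disk around $\beta_{i+t}$ whose radius is a third of the distance to the rest of the cycle. In particular, the $\Delta_i'$ are disjoint. Moreover,
\begin{equation}\label{deg2}
\mbox{\it for $t\le2N$, $f^t$ has degree at most $2$ on each component of $f^{-t}(\Delta_i')$.}
\end{equation}
To see this, it is enough to consider a component $Y$ that contains $0$. Let $s\ge1$ be the first time with $c_s\in\Delta_i'$. By the above, $n$ divides $t-s$, and $f^s(Y)$ is the univalent pullback of $\Delta_i'$ that contains $\beta_i$. So $Y$ lies in the component of $f^{-s}(\Delta_i')$ containing $0$. There $f^s$ has degree two, by the minimality of $s$.

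\medskip
{\it C. Collars of the petals.}
The arc of a petal $K_j\subset E$ lifts under $\Pi_i$ to an interval of $\R$ of length at most $\ell$. Let $\sigma_j$ be the geodesic of $S$ with the same endpoints. The half-planes bounded by these geodesics project injectively to disjoint subsets of $H_i$. The {\it collar} of $K_j$ is the projection of the part of the half-plane within distance $1$ of $\sigma_j$. We claim that
\begin{equation}\label{collar}
\mbox{\it a collar consists of two tails in $\Delta_i$ and a middle part of length $\le C\ell$.}
\end{equation}

Indeed, Harnack's inequality along $\gamma_i$ gives $G_E\circ\Pi_i\le e^{C\ell}\im z$ in the lower half of $S$. Take $h=\exp(-C_A\ell)$ with $C_A$ large. Then $|\Pi_i|\le C$ for $\im z\le h$, and the path of the Claim, lifted to $S$, joins the corner $\zeta$ to the semicircle $|z-\zeta|=h$. The points of a Stolz angle at $\zeta$ with $|z-\zeta|\le h/2$ see this path with harmonic measure at least $1/C$. By the two-constants theorem, $|\Pi_i|\le Ce^{-A\lambda/C}$ at these points, with $C$ independent of $A$. For large $A$ they are therefore mapped into $\Delta_i$. Finally, the part of $\sigma_j$ above the height $h/C$ has length at most $C\ell$. This proves (\ref{collar}).

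By Lindel\"of's theorem, the projection of $\sigma_j$ lands at $\beta_i$ at both ends. So it bounds a Jordan domain $B_j$, which is the union of the projected half-plane and $K_j\setminus\{\beta_i\}$. It meets no other petal. Suppose that $f^t:K_{j-t}\to K_j$ has degree $d$. Pulling $B_j$ back along the petals gives a Jordan domain that is mapped with the same degree $d$. It contains all of $K_{j-t}$ except $d$ preimages of $\beta_i$, and its boundary is lined with $d$ copies of the collar.

\medskip
{\it D. The bound $\lambda\le Cq$.}
By Lemma~\ref{pair}, some two sets $E,E'$ of the cycle bound an annulus
$$\{(y,\theta):y\in\R/w\Z,\ 0<\theta<\pi\},\qquad w\ge\ell/C.$$
Place $\infty$ at $y=0$, and take $|y|\le w/2$. Put $G=G_{E\cup E'}$, and let $\omega$ be the harmonic measure at $\infty$. If $\infty$ has coordinate $\theta_\infty$ and $a=\sin\theta_\infty$, then
$$G\asymp ae^{-|y|}\sin\theta\ \mbox{ for }|y|\ge1,\qquad\omega(E),\ \omega(E')\ge a/C.$$
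We have $\min(1,G\circ F)\le e^\lambda G$. By (A2), $\omega(K_{j+n})\le e^\lambda\omega(K_j)$ for the petals of $E\cup E'$. So each of these petals has measure at least $ae^{-Cq\lambda}$. Hence the arc of no petal is contained in $\{|y|\ge D_0\}$, where $D_0=Cq\lambda$.

Put $D_1=D_0+C\lambda$, with a large $C$ determined below. If $w\le4D_1$, then $\ell\le Cq\lambda$, as desired. Suppose that $w>4D_1$.

Call a petal {\it deep} if its arc meets $\{|y|\ge D_0\}$. Each of $E$ and $E'$ has at most two deep petals. As $q>5$, there is $1\le k\le5$ such that $F^k$ maps no deep petal to a deep one. Let $v$ be the harmonic measure, in the annulus, of the arcs of the petals that are not deep. Then $v\le Ce^{D_0-|y|}\sin\theta$ for $|y|\ge D_0+1$. Choose $b=ae^{-D_0}/C$ so that $bv\le G/2$ there. The function
$$u=\max(G-bv,0)\circ F^k$$
is subharmonic in $\C$ and vanishes on $E\cup E'$. For $|y|\ge D_1$ we have
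$$G\circ F^k\le Cae^{k\lambda-D_1}\le b/C.$$

The image under $F^k$ of the segment $y=w/2$ joins $E$ to $E'$, so it crosses the circle $\theta=\pi/2$. By the last inequality it does so where $|y|\ge D_0+1$. Therefore $\max u\ge ae^{-w/2}/C$ on this segment.

Let $\tau(y)$ be the length of the zero set of $u$ on the segment with abscissa $y$. Apply (A1) in the rectangle $|y|\ge D_1$, and use $\pi/(\pi-\tau)\ge1+\tau/\pi$. Comparing with the lower bound just obtained, we find that on one of the two intervals $I=\{D_1\le\pm y\le w/2\}$,
\begin{equation}\label{tau}
\int_I\tau(y)\,dy\le C\lambda.
\end{equation}

Now we bound this integral from below. Let $K_j$ be deep, and let $B_j'$ be the pullback of $B_{j+kn}$ around $K_j$. It has degree at most two. Since $K_{j+kn}$ is not deep, $v\ge1/2$ on its half-plane. Hence $u=0$ on $B_j'\cap\{|y|\ge D_1\}$.

For almost every $y\in I$, the segment with abscissa $y$ lands at both ends on deep petals, inside the corresponding domains $B_j'$. So it crosses a copy of a collar at the side of $E$, and another at the side of $E'$. Suppose that both crossings meet tails. The disks $\Delta_i'$ are disjoint, so the segment then crosses the annulus between a component of some $F^{-k}(\Delta_i)$ and the surrounding component of $F^{-k}(\Delta_i')$. Only boundedly many such annuli are involved, and by (\ref{deg2}) their moduli are at least $1/C$. So these $y$ form a set of measure at most $C$.

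For the other $y$, a piece of the segment of length at most $\tau(y)$ crosses the middle part of one of at most eight copies of collars. By (\ref{collar}) this family of pieces has extremal width at most $C\ell$. Thus $\int dy/\tau(y)\le C\ell$ over a subset of $I$ of measure at least $w/4-C$. With (\ref{tau}) and the Cauchy--Schwarz inequality this gives $w^2\le C\ell\lambda$, so $\ell\le C\lambda$. In both cases $\ell\le Cq\lambda$, that is,
\begin{equation}\label{lq}
\lambda\le Cq.
\end{equation}

\medskip
{\it E. Growth of $f^N$ near a petal.}
We show that every petal $K$ has a bounded neighborhood $U$ with
\begin{equation}\label{petal}
\cp(K,U)\le C\lambda,\qquad G_K\circ f^N\le e^{C\lambda}\ \mbox{ on }U.
\end{equation}
We repeat the proof of Lemma~\ref{protect}, with collars in place of the $H_i$. Puncture the plane at $c_1,\dots,c_{2N}$. The $N$ collars are disjoint, so the collar of some petal $K_j\subset E_i$ has bounded area. Choose $0\le s<N$ with $f^s(K)=K_j$. Puncture also at the images of two points that realize $\diam K$, and call the result $X$.

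By (\ref{collar}), some curve that runs along the middle part of this collar has $X$-length at most $C\sqrt\ell$. Extend it through the tails to a Jordan curve through $\beta_i$ that surrounds $K_j\setminus\{\beta_i\}$. Pull this curve back along the petals by $f^{N+s}$. The degree is at most $4$. Let $U$ be the union of the following sets:
\begin{itemize}
\item the inside of the lifted curve;
\item the $1$-neighborhoods, in $f^{-N-s}(X)$, of the lifted middle arcs;
\item the components of $f^{-N-s}(\Delta_i'')$ that contain the lifted tails.
\end{itemize}
The neighborhoods contribute at most $C\lambda$ to the capacity. By (\ref{deg2}), the last components contribute at most $C$.

The set $f^N(U)$ lies in the analogous union for $f^s$. A component of $f^{-s}(\Delta_i'')$ in this union meets $K$. The surrounding component of $f^{-s}(\Delta_i')$ does not contain $K$, because $f^N$ is injective on $\Delta_i'$. By (\ref{deg2}) the inner component thus has diameter at most $C\diam K$. The middle arcs start in these components, and have length at most $C\lambda$ in $f^{-s}(X)$. As in Lemma~\ref{protect}, $G_K\le e^{C\lambda}$ on the whole union. This proves (\ref{petal}).

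\medskip
{\it F. Conclusion.}
Let $K$ and $K^*$ be the petals adjacent to a corner $\zeta\in\R$, and put $G^*=G_{K\cup K^*}$. By (\ref{petal}) and Lemma~\ref{growth},
\begin{equation}\label{gstar}
\min(1,G^*\circ f^N)\le e^{C\lambda}G^*.
\end{equation}
The local inverse of $f^N$ at $\beta_i$ lifts to a self-map $\phi$ of $S$ that maps the arcs of $K$ and $K^*$ into themselves. By reflection $\phi$ is analytic at $\zeta$. It fixes $\zeta$ and attracts the external ray to it, so $\phi'(\zeta)=e^{-s}$ with $s\ge0$. Near $\zeta$ we have $G^*\circ\Pi_i\asymp\im z$. Iterating (\ref{gstar}) gives $s\le C\lambda$.

We finish as in the usual proof of the Pommerenke--Levin--Yoccoz inequality. The quotient of a half-neighborhood of $\zeta$ by $\phi$ is an annulus of modulus $\pi/s$. The $q$ corners give $q$ such annuli, which embed disjointly in the torus $\C^*/\rho^q$. In logarithmic coordinates this torus has area $2\pi qx$, and the core curves have length at least $qx$. Hence $q\pi/s\le2\pi/(qx)$. With (\ref{lq}),
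$$q^2\epsilon/4\le s\le C\lambda\le Cq.$$
So $q$ is bounded, and Theorem~\ref{yoc} is proved. \qed

\section{Bifurcations}\label{bif}
We prove Theorem~\ref{ext}.

\subsection{Multipliers away from 1}
\begin{lem}\label{crit}
There is $\kappa>0$ as follows. If a periodic orbit has multiplier $\rho=e^{x+i\eta}$ with $|\eta|\le\pi$ and $0<x\le\kappa|\eta|^{9/4}$, then $d\rho/dc\ne0$.
\end{lem}
\begin{proof}
{\it A.} Let $O$ be the orbit and $n$ its period, and suppose that $d\rho/dc=0$. Then $n\ge2$. Put
$$A(z)=\sum_{b\in O}\Big(\frac1{(z-b)^2}+\frac{(f^n)''(b)}{\rho(1-\rho)(z-b)}\Big),\qquad TA(z)=\sum_{f(w)=z}\frac{A(w)}{f'(w)^2}.$$
By~\cite[Sect.~3.1]{L1}, $A-TA=-\rho'/(\rho(z-c))$. Thus $A=TA$. Comparing expansions at infinity gives $A=O(z^{-3})$.

Let $j=\lceil1/|\eta|\rceil$ and $F=f^{jn}$. For small $\kappa$,
\begin{equation}\label{away}
|\rho^j|\le2,\qquad|\rho^{-j}-1|\ge1/2.
\end{equation}
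For each local branch $\phi$ of $F^{-1}$ put $k_\phi=(\phi')^2(A\circ\phi)/A$. Then $\sum k_\phi=1$. The function $e=\sum|k_\phi|-1$ is non-negative, and $\sum|\im k_\phi|\le C(\sqrt e+e)$. Remove small disks around $O$ and change variables in $\int\sum|k_\phi||A|$. Each of the $n$ double poles contributes $2\pi jx$, so
\begin{equation}\label{loss}
\int_\C e\,|A|=2\pi njx.
\end{equation}
Call the zeros of $A$ and the solutions of $A'^2=4A^3$ {\it special points}. The two sides of this equation have different orders at infinity, so there are at most $8n$ special points.

{\it B. Choice of a point of the orbit.} Let $R$ be a large absolute constant, fixed in step D, and let $\delta=10^{-5}/R$. For $b\in O$ let $d_b$ be the distance from $b$ to $O\setminus\{b\}$.

By (A5), for at least half of the points $b$ the following holds. The set $(O\setminus\{b\})\cap B(b,8Rd_b)$ is covered by at most $C$ disks, of radii at least $d_b/C$ and with sum of radii at most $2\delta d_b$, each of which meets this set. Let $Z_b$ be the union of the concentric disks with doubled radii, and $V_b=B(b,4Rd_b)\setminus Z_b$.

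If two sets $V_b$ intersect, the corresponding $d_b$ are comparable. As the disks $B(b,d_b/2)$ are disjoint, the $V_b$ have bounded overlap. So we can fix $b$ such that $V_b$ contains at most $C$ special points and at most $Cj$ critical values of $F$, and such that $\int_{V_b}e|A|\le Cjx$. Write $d=d_b$.

{\it C. Circles and segments.} Let $r=2^{-m}Rd$, $m\ge0$. Use the coordinate $(z-b)/r$, and treat $A$ as a quadratic differential. Consider the circles centered at $0$, and the radial segments, in the annulus $1/2\le|z|\le2$. For a suitable $C$, most of them stay at distance at least $1/C$ from $Z_b$ and from the special points. Call these {\it clear}.

In a neighborhood of fixed size of the clear curves,
\begin{equation}\label{low}
|A|\ge1/C.
\end{equation}
Indeed, locally there $y=A^{-1/2}$ satisfies $y\ne0$ and $y'\ne1$. By (A4), a bound for $|y|$ at one point propagates along the connected union of the clear curves. If $r\le d/4$, then $z^2A$ is holomorphic inside each of these circles and equals $1$ at $0$, which gives such a point. For the boundedly many larger $r$, we start from the preceding annulus.

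Let $\Theta=\sum|k_\phi'|$. Let $\varrho$ be the distance to the critical values of $F$, truncated at $1/C$. The branches are holomorphic on $B(z,\varrho)$, so
$$\Theta(z)\le C\varrho^{-3}\int_{B(z,\varrho/2)}(\sqrt e+e).$$
Most clear curves lie in the set $\{\varrho\ge1/(Cj)\}$, and on this set $\int\varrho^{-2}\le Cj\log2j$. By (\ref{low}), the integral of $\Theta$ over the union of these curves is at most
$$C\sqrt{jx\cdot j\log2j}+Cj^2x\le C\sqrt\kappa.$$
Therefore we can choose circles $\Gamma_m$ around $b$, with radii between $r$ and $2r$, and radial segments that join consecutive circles, such that the following holds. They avoid the critical values; $\int\Theta\,|dz|\le C\sqrt\kappa$ along each of them; and each circle contains a point where $e<1/2$.

{\it D. Continuation of a branch.} Let $\phi$ be the branch that fixes $b$. Then $k_\phi(b)=1$. We show, by induction from large $m$ down to $m=0$, that $\phi$ extends univalently to the inside of $\Gamma_m$, and that $|k_\phi-1|\le C\sqrt\kappa$ on $\Gamma_m$.

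Continue $\phi$ from $\Gamma_{m+1}$ along the radial segment and around $\Gamma_m$. The function $k_\phi$ changes by at most $C\sqrt\kappa$, so $|k_\phi|>3/4$ all the way. At a point where $e<1/2$ only one branch has this property. Hence $\phi$ is single-valued on $\Gamma_m$. The polynomial $F$ maps the Jordan curve $\phi(\Gamma_m)$ homeomorphically onto $\Gamma_m$, so it is univalent inside this curve. This extends $\phi$.

The errors do not accumulate. If $A$ has no zero between $\Gamma_{m+1}$ and $\Gamma_m$, then $k_\phi$ is holomorphic there, and has the same mean value on both circles. This is the case for all but $C$ values of $m$. The induction is complete.

Thus $\phi$ is univalent on $B(b,Rd)$. Let $b'\in O$ be at distance $d$ from $b$. By (\ref{away}) and Koebe's theorem, the image of $\phi$ contains $b'$. As $F(b')=b'$, we get $\phi(b')=b'$. The distortion theorem now gives $|\rho^{-j}-1|\le100/R$. For $R=1000$ this contradicts (\ref{away}).
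\end{proof}

A periodic orbit with $|\rho|\le e$ contains a point with $|2b|\le e$, and this forces $|c|\le5$. Also $d\rho/dc\ne0$ when $|\rho|=1$ and $\rho\ne1$, see~\cite{DH1}. Hence, for every $W$, the map $\psi_W$ continues along the radii to the region
\begin{equation}\label{region}
\rho=e^{x+i\eta},\qquad x<\kappa|\eta|^{9/4},\quad0<|\eta|\le\pi.
\end{equation}
It remains to treat a neighborhood of $\rho=1$.

\subsection{Postcritically finite maps}
\begin{lem}\label{pcf}
Suppose that the set $\{c_t:t\ge1\}$ has $P<\infty$ points. Let $\rho$ be the multiplier of a repelling orbit $O$ of period $n$. Then $|\rho^q-1|\ge\min(1,n/P)/C$ for all $q\ge1$.
\end{lem}
\begin{proof}
For $c=0,-2$ we have $|\rho|\ge2$. In the other cases the orbifold of $f$ is hyperbolic, of area at most $2\pi P$, and its cone points have order two. Let $\theta=|\rho^q-1|$ be small, and put $F=f^{nq}$.

For $b\in O$ let $\Pi_b$ be the universal covering of the orbifold by the unit disk with $\Pi_b(0)=b$. There is a self-map $\phi_b$ of the disk with $F\circ\Pi_b\circ\phi_b=\Pi_b$, $\phi_b(0)=0$ and $|\phi_b'(0)-1|\le2\theta$. Its only fixed point is $0$.

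The function $1-\phi_b(z)/z$ has positive real part. By the weak-type estimate for the radial maximal function, it is bounded by $C\theta$ on a set of radii of measure $\pi$. Let $Y_b$ be the part of these radii where $|z|<1-C_1\theta$, with $C_1$ a large absolute constant. Its hyperbolic area is at least $1/(C\theta)$. By Harnack's inequality, $\phi_b$ is as close to the identity as we wish on the unit ball around each point of $Y_b$.

No non-trivial deck transformation is close to the identity on such a ball. Otherwise, by Margulis' lemma, these transformations lie in an infinite cyclic group, with a generator $\gamma$ that is close to the identity. The locally defined map $\phi_b^{-1}\gamma\phi_b$ preserves $\Pi_b$, so it is a deck transformation. Its displacement has nearly the same size and direction as that of $\gamma$, so it equals $\gamma$. Then $\gamma$ commutes with $\phi_b$ and fixes $0$, which is impossible.

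Suppose now that $\Pi_b(z)=\Pi_{b'}(z')$, with $z\in Y_b$ and $z'\in Y_{b'}$. Identify the two coverings so that $z=z'$. Near this point $\phi_b^{-1}\phi_{b'}$ is a deck transformation close to the identity. So $\phi_b=\phi_{b'}$. The fixed points then coincide, so $b=b'$ and the identification fixes $0$. Thus the disjoint union of the $Y_b$ projects at most two-to-one, and $n/(C\theta)\le4\pi P$.
\end{proof}

\subsection{Multipliers near 1}
\begin{lem}\label{step}
There is $\theta_0>0$ as follows. Let $t=p/q\ne0$ and $0<\theta\le\theta_0$. Suppose that $\psi_W\circ\exp$ continues holomorphically to $B(2\pi it,\theta/q^2)$. Then $\psi_{W(t)}$ continues holomorphically to $B(1,\theta^2/C)$.
\end{lem}
\begin{proof}
Let $n$ be the period of $W$, and put $N=nq$, $W'=W(t)$ and
$$c(\zeta)=\psi_W\big(\exp(2\pi it+\theta\zeta/q^2)\big),\qquad|\zeta|<1.$$
Let $k\ge2$ be an absolute constant, chosen below. The map $f_{c(\zeta)}$ has an orbit of period $n$ with $|\rho^q-1|\le2\theta/q$. If $\theta_0$ is small, Lemma~\ref{pcf} shows that the points $0,c_1,\dots,c_{(k+1)N}$ are distinct for all $\zeta$. Their holomorphic motion extends to $\C$ by S\l odkowski's theorem~\cite{Sl}. Any two parameters in $B(0,1/2)$ are related by a $9$-quasiconformal map of this motion.

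Consider a parameter in a component of period $N$ with multiplier in $(0,1)$. The return map to the Fatou component of $0$ is conformally conjugate to $(z^2+a)/(1+az^2)$ on the unit disk, with $0<a<1/3$. The orbit of $0$ is real and increasing. The hyperbolic distance between its $k$-th and $(k+1)$-st points decreases to zero as $k\to\infty$, also for $a=0$ and $a=1/3$. By Dini's theorem it does so uniformly in $a$.

{\bf Claim.} {\it If $|\zeta|<1/2$ and $c(\zeta)$ is the root of a component $W''$ of period $N$, then $W''=W'$.}

Choose $\zeta'$ near $0$ and $\zeta''$ near $\zeta$ with $c(\zeta')\in W'$ and $c(\zeta'')\in W''$, both with multipliers in $(0,1)$. For $c(\zeta')$, let $e$ be the hyperbolic geodesic from $c_N$ to $0$ in the Fatou component. It has class $W'$. Its image $f^{kN}(e)$ is the geodesic from $c_{(k+1)N}$ to $c_{kN}$. For large $k$, the diameter of this image is at most twice the distance between its endpoints.

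Follow the motion along a path from $\zeta'$ to $\zeta''$, and lift this isotopy by $f^{kN}$. The lift follows $0,c_1,\dots,c_N$. So it deforms $e$ into a path $e''$ of class $W'$ for the parameter $c(\zeta'')$. By quasisymmetry, at this parameter
$$\diam f^{kN}(e'')\le C|c_{kN}-c_{(k+1)N}|.$$
If $k$ is large, this is less than the distance from $c_{kN}$ to the Julia set. So $e''$ lies in the Fatou set and has class $W''$. The Claim follows.

The multiplier $\rho_{W'}$ is holomorphic near $c(0)$. It continues analytically along any path that avoids the roots of primitive components of period $N$, see~\cite[Sect.~4.2]{L2}. By the Claim it defines a holomorphic function $\sigma(\zeta)$ in $B(0,1/2)$. We have $\sigma(0)=1$. Guckenheimer's formula $d\rho_{W'}/d\log\rho_W=-q^2$ at $c(0)$ (see the same section) gives $\sigma'(0)=-\theta$.

Consider the ratio $|c_{3N}-c_{2N}|/|c_{2N}-c_N|$. By the model above and Koebe's theorem, it is at least $1/C$ at $c(\zeta')$. It is at most $C\sigma(\zeta)$ at any $\zeta$ where $\sigma(\zeta)$ is small and positive. By quasisymmetry, $\sigma$ therefore omits a fixed interval $(0,1/C]$. By Montel's theorem $|\sigma|\le C$ on $B(0,1/4)$. By Landau's theorem the local inverse of $\sigma$ extends to $B(1,\theta^2/C)$. Then $c\circ\sigma^{-1}$ is the required continuation.
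\end{proof}

\subsection{Proof of Theorem~\ref{ext}}
We show by induction that $\psi_W$ extends to $B(1,r_0)$, for a small absolute constant $r_0$. For the main cardioid, $\psi_W$ is a polynomial. Assume the statement for $W$, and let $t=p/q\in(-1/2,1/2]$, $t\ne0$. Note that $1/q\le|t|$.

If $|e^{2\pi it}-1|\le r_0/2$, then Lemma~\ref{step} applies with $\theta=\theta_0$. Otherwise $|t|\ge r_0/4\pi$. The region (\ref{region}) contains the image under $\exp$ of $B(2\pi it,\kappa|t|^{9/4})$, and $|t|^{9/4}\ge|t|^{1/4}/q^2$. So Lemma~\ref{step} applies with $\theta=r_0^{1/4}/C$.

In both cases $\psi_{W(t)}$ extends to the disk of radius $r_0^{1/2}/C$ around $1$. This radius exceeds $r_0$ if $r_0$ is small. Finally, $B(1,r_0)$, the unit disk and the region (\ref{region}) cover a fixed disk $B(0,e^{\epsilon_0})$. \qed

\section{Primitive components}\label{primsec}
We prove Theorem~\ref{prim}. We need complex bounds that persist when the small Julia set becomes slightly disconnected. This is why quasiregular maps were allowed in Sect.~\ref{cyc}.

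\subsection{Bound for the geodesics}
\begin{lem}\label{geod}
There is $B$ as follows. Let $g_\nu$ be a sequence of maps with cycles of continua, of periods $n=n_\nu\ge2$, such that $E_0=g_\nu^{-1}(E_1)$. Suppose that for each $k$ the dilatations of the $g_\nu^t$, $t\le kn$, tend uniformly to $1$. If $\ell(g_\nu)$ tends to a finite limit $\ell$, then $\ell\le B$.
\end{lem}
\begin{proof}
We omit the index $\nu$ where possible, and pass to subsequences freely. Let $K$ be a large absolute constant, chosen in step C. Suppose that $\ell$ is large in terms of $K$.

{\it A.} Call $i$ {\it regular} if the $i$-th circle carries at most $D$ of the arcs of Sect.~\ref{rect}, and they cover all but a length $D$ of it. There are at most $Cn/D$ other indices. The arcs on their circles, with their partners, have total length at most $Cn(\ell/D+1)$. Fix a large $D$. Then some arc $J$ has $|J|\ge\ell/C$, and $R(J)$ joins $E_i$ to $E_j$ with both $i$ and $j$ regular. We allow $i=j$.

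Put $G=G_{E_i\cup E_j}$. Its total flux is $2\pi$, so comparison with $\im z$ on $H_i$ and $H_j$ shows that $\max G\ge1/(C\ell)$ on $\gamma_i\cup\gamma_j$. Replacing $J$ by its partner if necessary, we get a point $z_0$ on the middle line of $S$ with $G(\Pi_i(z_0))\ge1/(C\ell)$.

Take $U$ from Lemma~\ref{protect} for $t=Kn$. Its capacity is much less than $|J|$. So each of the two outer sixths of $R(J)$ contains a vertical segment that projects into $U$. The function $G\circ g^{Kn}\circ\Pi_i$ is at most $\exp(C_K\sqrt\ell)$ on these segments, and vanishes on the horizontal sides. It is subharmonic after a $2$-quasiconformal change of variable. Hence, if $J'$ is the middle third of $J$,
\begin{equation}\label{small}
G\circ g^{Kn}\circ\Pi_i\le\exp(C_K\sqrt\ell-\ell/C)<G(\Pi_i(z_0))\quad\mbox{on }R(J').
\end{equation}

{\it B.} The continuum $E_i$ is a component of $g^{-n}(E_i)$ of degree two. So there is a lift $\phi_\nu:S\to S$ with $g^n\circ\Pi_i\circ\phi_\nu=\Pi_i$ that maps $\R$ onto $\R$ and satisfies $\phi_\nu(z+2\ell_i)=\phi_\nu(z)+\ell_i$. Normalize it by a deck translation, and extend it by reflection. Then the $\phi_\nu$ converge to a holomorphic self-map $\phi$ of $\{|\im z|<\pi\}$. By the Schwarz lemma, $0<\phi'<1$ on $\R$, and $|\re\phi^K(z)-\phi^K(\re z)|\le C$ on the middle line of $S$.

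By (\ref{small}), the points $\phi^K(z_0+r\ell_i)$, $r\in\Z$, avoid the interior of $R(J')$. Two consecutive ones lie on opposite sides of it. So there is an interval $T\subset\R$ of length $\ell_i$ with $|\phi^K(T)|\ge\ell/C$. All the intervals $T_k=\phi^{K-k}(T)$, $0\le k\le K$, then have lengths between $\ell/C$ and $\ell_i$.

Hence $T_k$ and $T_{k+p}$ intersect modulo $\ell_i$ for some $k\ge0$ and $p\ge1$ with $k+p\le C$. Let $\tau$ be the translate of $\phi^{-p}|_\R$ by a multiple of $\ell_i$ for which $\tau(T_k)$ meets $T_k$. For $m\le K/C$, the intervals $\tau^m(T_k)$ have length at most $\ell$, and consecutive ones intersect. So $|\tau(y)-y|\le2\ell$ on them.

The function $\tau(y)-y$ is increasing, and it gains at least $\ell_i$ over a period. Therefore all these intervals lie within $3\ell$ of the fixed point of $\tau$. Along an orbit of $\tau$ the steps grow. We conclude that
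\begin{equation}\label{slow}
|\tau(y)-y|\le C\ell/K\quad\mbox{on }T_k.
\end{equation}

{\it C.} Since $i$ is regular, $T_k$ contains an interval $J^*$ of length at least $\ell/C$ that lies in one of the arcs of Sect.~\ref{rect}. Let $L$ be the boundary line of $S$ that contains the upper side of $R(J^*)$. It lies over some $E_l$. Let $\tilde H_0$ be the lower half of $S$, and $\tilde H_L$ the lift of $H_l$ adjacent to $L$. Their union covers $R(J^*)$, except for a set $Z$ of bounded area.

The inverse of $\tau$ extends to a holomorphic self-map $\psi$ of $\{|\im z|<\pi\}$. It is a limit of lifts $\psi_\nu$ of $g^{-pn}$. By (\ref{slow}), $1-\psi'$ has mean $O(1/K)$ on $\tau(J^*)$. Near a point where $\psi'$ is close to $1$, the map $\psi$ is close to a horizontal translation on large compact sets, by the Schwarz lemma. So if $K$ is large, $\psi_\nu(R(J^*)\setminus Z)$ covers all but an arbitrarily small fraction of the area of $R(J^*)$.

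Let $H'$ be the component of $g^{-pn}(H_l)$ adjacent to $E_l$, and $\tilde H'$ its lift adjacent to $L$. We have $\md H'\ge1/(C\ell)$, and every vertical segment of $R(J^*)$ crosses $\tilde H'$. By the length--area inequality, $\tilde H'\cap R(J^*)$ has Euclidean area at least $\ell/C$, with $C$ independent of $K$. Thus, for large $K$, the map $\psi_\nu$ sends a point of $\tilde H_0\cup\tilde H_L$ into $\tilde H'$.

It maps $\tilde H_0$ onto a lift adjacent to $\R$, which is disjoint from $\tilde H'$. So $\psi_\nu(\tilde H_L)=\tilde H'$, and $\psi_\nu$ preserves $L$. In the coordinate given by $\Pi_l$, it satisfies $\psi_\nu(z+2^p\ell_l)=\psi_\nu(z)+\ell_l$. As in step B, the limit $\psi$ is analytic on $L$ and has an attracting fixed point there. It has another one on $\R$. This contradicts the Denjoy--Wolff theorem.
\end{proof}

\subsection{Complex bounds}
A {\it $\mu$-chain} of period $n\ge2$ for $f_c$ is a sequence of disjoint Jordan domains $V_1,\dots,V_n$ with the following properties:
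\begin{itemize}
\item $c\in V_1$, and $f:V_i\to V_{i+1}$ is conformal for $i<n$;
\item $U=f^{-1}(V_1)$ is compactly contained in $V_n$, and $\md(V_n\setminus\overline U)>\mu$.
\end{itemize}
Then $F=f^n:U\to V_n$ is quadratic-like. Let $U^k$ be the set of $z$ with $z,F(z),\dots,F^k(z)\in U$. The {\it class} of the chain is that of a path from $c_n$ to $0$ in $V_n$.

We normalize $F$ by the coordinate $az$, where $a=a(c)=(f^{n-1})'(c)$. In this coordinate $F''(0)=2$.

\begin{prop}\label{bounds}
There is $\mu_0>0$ as follows. For every $\mu>0$ there is $k$ such that, if $f_c$ has a $\mu$-chain with $0\in U^k$, then it has a $\mu_0$-chain of the same period whose domain $U'$ contains $U^k$.
\end{prop}
\begin{proof}
Suppose that we have counterexamples for $k=\nu\to\infty$. The conformal radii at $0$ of the normalized domains $V_n$ are bounded. Otherwise, by Koebe's theorem, a round disk in $V_n$ would give a chain of arbitrarily large modulus. So we may assume that the normalized maps $F_\nu$ converge to a quadratic-like map $F_\infty$, see~\cite[Ch.~5]{Mc}. Its filled Julia set $K_\infty$ is connected.

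By a cut-off function, change $F_\nu$ into a map that equals $F_\infty$ near $K_\infty$ and equals $F_\nu$ outside a neighborhood of $K_\infty$. If these neighborhoods shrink to $K_\infty$ slowly enough, the dilatations tend to $1$. Compose the new map with the inverse of $f^{n-1}:V_1\to V_n$, and extend it by $f$ outside $U$. This gives a quasiregular map $g_\nu$.

An orbit of length $kn$ visits $U$ at most $k$ times. The set $E_0=K_\infty$ and its pullbacks $E_i\subset V_i$ form a cycle of continua, and $\ell(g_\nu)$ is bounded in terms of $\mu$. By Lemma~\ref{geod} we may assume that $\ell(g_\nu)\le2B$.

Let $V_n'=E_0\cup\Pi_0(\{0<\im z<\pi/4\})$. Pull it back along the cycle by $g_\nu$, to get $V'_{n-1},\dots,V_1'$ and $U'$. Any limit of the corresponding lifts $S\to S$ is holomorphic and real on $\R$, so it does not increase $\im z$. Hence $V_i'\subset E_i\cup H_i$ for large $\nu$, and these domains are disjoint.

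For the limit $\phi$ of the lifts of $g_\nu^{-n}$, the positive harmonic function $\im z-\im\phi(z)$ has period at most $4B$. Its mean on the line $\im z=\pi/4$ is $\pi/8$. By Harnack's inequality it is at least $1/C$ on this line. So $\md(V_n'\setminus\overline{U'})>\mu_0$, for an absolute constant $\mu_0$.

The domain $U'$ contains a neighborhood of $K_\infty$ of fixed size. For large $\nu$ it therefore contains $U^\nu$ and the set where $g_\nu\ne f$. So the $V_i'$ form a $\mu_0$-chain for $f$ itself. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{prim}}
Let $W$ be primitive, of period $n\ge2$. Let $k_0\ge2$ be given by Proposition~\ref{bounds} for $\mu=\mu_0/2$. Let $\delta>0$ be a small absolute constant. For multiples $0<l<k$ of $3k_0$ define the polynomial
$$\xi_{k,l}(c)=a(c)(c_{kn}-c_{ln}).$$
Let $\Lambda_{k,l}$ be the set of $c$ such that $|\xi_{k,l}(c)|<\delta$ and $f_c$ has a $\mu_0$-chain of class $W$ with $0\in U^k$.

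{\it A. The set $\Lambda_{k,l}$ is a union of components of $\{|\xi_{k,l}|<\delta\}$.} It is open. Let $c$ be a limit point with $|\xi_{k,l}(c)|<\delta$. Take a Carath\'eodory limit of the chains and shrink it slightly. We get a $\mu_0/2$-chain of class $W$ with $0\in U^{k-1}$. In particular, $F^l(0)\in U^{3k_0-1}$.

This set is surrounded in $U^{k_0+1}$ by an annulus of modulus at least $1/C$. The inner disk of the annulus has normalized diameter at least $1/C$, because it is the domain of a quadratic-like map with $F''(0)=2$. For small $\delta$ it follows that $F^k(0)\in U^{k_0+1}$. So $0,F(0),\dots,F^{k+1}(0)$ all lie in the disk $U^{k_0}$. Proposition~\ref{bounds} gives a $\mu_0$-chain with $U'\supset U^{k_0}$. It has the same class, so $c\in\Lambda_{k,l}$.

{\it B. The degree of $\xi_{k,l}$ on $\Lambda_{k,l}$ is at most $(l+1)2^k$.} We have $a\ne0$ on this set. At a zero of $\xi_{k,l}$ the critical orbit never leaves $U$. So $c$ belongs to a primitive copy of period $n$, and by the class condition this copy is $M_W$. After straightening, $c$ satisfies $c_k=c_l$. Hence there are at most $2^k$ zeros.

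To bound their multiplicities, put $p=(k-l)n$ and write
$$c_{kn}-c_{ln}=c_p\prod_{j=0}^{ln-1}(c_{j+p}+c_j).$$
At a Misiurewicz parameter exactly one factor vanishes. At a center in $M_W$ at most $l+1$ factors vanish, since $j$ must be a multiple of its period. By the transversality theorems of~\cite{DH1}, all these zeros are simple.

{\it C. Conclusion.} By Proposition~\ref{bounds}, every $c\in M_W$ has a $\mu_0$-chain of class $W$ with connected Julia set. The normalized critical orbit of $F$ is then bounded by an absolute constant. By the pigeonhole principle, $c\in\Lambda_{k,l}$ and $|\xi_{k,l}(c)|<\delta/2$ for some $l<k\le C$.

By A and B, $M_W$ is thus covered by at most $C$ components of the sets $\Lambda_{k,l}\cap\{|\xi_{k,l}|<\delta/2\}$. Each of them is surrounded in its $\Lambda_{k,l}$ by an annulus of modulus at least $1/C$. The set $\partial M_W$ is connected and lies in $\partial M$. So one of these components meets $\partial M$ and has diameter at least $\diam M_W/C$.

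Hence some $\Lambda_{k,l}$ contains a disk of radius $\diam M_W/C$ centered on $\partial M$. In this disk $c_1,\dots,c_{n-1}$ do not vanish, because the domains of a chain are disjoint. So the disk contains no center of period less than $n$. Centers accumulate at every point of the compact set $\partial M$. Therefore the radius tends to zero as $n\to\infty$. \qed

\section{Appendix: classical tools}
\noindent{\bf (A1)} (Carleman and Tsuji; see~\cite[Ch.~III]{T}.) Let $0\le u\le1$ be subharmonic in $(-\alpha,\beta)\times(0,\pi)$ and tend to zero on the horizontal sides. Let $\vartheta(y)$ be the length of the set $\{u>0\}$ on the segment with abscissa $y$. Then on the segment $y=0$,
$$u\le C\exp\Big(-\pi\int_{1-\alpha}^{-1}\frac{dy}{\vartheta}\Big)+C\exp\Big(-\pi\int_1^{\beta-1}\frac{dy}{\vartheta}\Big).$$
The analogous one-sided estimate holds in a disk, in logarithmic coordinates, for a function whose positivity set contains no concentric circle.

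\smallskip\noindent{\bf (A2)} (Grishin; see~\cite{Fu}.) Let $0\le u_1\le u_2$ be continuous subharmonic functions. On the set $\{u_2=0\}$, the Riesz measure of $u_1$ is at most that of $u_2$.

\smallskip\noindent{\bf (A3)} (Bagby~\cite{Ba}.) Let two probability measures lie on two disjoint continua. The logarithmic energy of their difference is at least $2\pi$ times the modulus of the annulus between the continua.

\smallskip\noindent{\bf (A4)} (Miranda~\cite{Mir}.) The holomorphic functions $y$ on a domain with $y\ne0$ and $y'\ne1$ form a normal family, the limit $\infty$ being allowed.

\smallskip\noindent{\bf (A5)} (Benjamini and Schramm~\cite[Lemma 2.3]{BS}.) Let $O\subset\C$ be finite, and let $d_b$ be the distance from $b\in O$ to the rest of $O$. Let $0<\delta<1$ and $s\ge2$. For all but $C(\delta)|O|/s$ points $b\in O$, there is $p\in\C$ such that $B(b,d_b/\delta)\setminus B(p,\delta d_b)$ contains fewer than $s$ points of $O$.

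\end{document}
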